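# The sharp Morse index bound for multiple-end solutions of the planar Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every double-well potential, a solution of the Allen–Cahn equation in $\mathbb R^2$ with $2n\ge4$ ends has Morse index at least $2n-3$. For the classical equation $\Delta u=u^3-u$ we construct, for every $n\ge 3$, solutions of index exactly $2n-3$. Their directions at infinity fill an open set of balanced configurations. Thus the earlier bound $n-1$, which was expected to be sharp, is not. Moreover, Liu and Wei's index formula $n(n-1)/2$ and their tangent cone theorem for the sine-Gordon equation both fail for the classical equation.

## 1. Introduction

Let $W\in C^\infty([-1,1])$ satisfy $W>0$ on $(-1,1)$ and $W(\pm1)=W'(\pm1)=0<W''(\pm1)$. We study
$$\mathcal N(u):=-\Delta u+W'(u)=0\quad\text{in }\mathbb R^2,\qquad |u|<1 .$$
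The Morse index $\operatorname{ind}u$ is the largest dimension of a subspace of $C_c^\infty$ on which $Q_u(\varphi)=\int|\nabla\varphi|^2+W''(u)\varphi^2$ is negative definite. Let $H$ be the increasing heteroclinic with $H(0)=0$, and let $\sigma=\int H'^2$.

We write $u\in\mathcal M_{2n}$ if there are $2n$ half-lines (the *ends*), with distinct unit directions $\nu_1,\dots,\nu_{2n}$, such that $u-H(\delta)\to0$ uniformly at infinity. Here $\delta$ is the distance to the half-lines, taken with alternating signs in the $2n$ sectors. This includes the $2n$-ended solutions of [4].

Put $e(u)=\frac12|\nabla u|^2+W(u)$ and $T(u)=e(u)I-\nabla u\otimes\nabla u$, so that $\operatorname{div}T(u)=\mathcal N(u)\nabla u$. For $u\in\mathcal M_{2n}$, the density $e(u)$ decays exponentially in $|\delta|$. Hence, for $a\in C_c(\mathbb R^2)$,
$$\frac1r\int a(\mathbf x/r)\,T(u)\,d\mathbf x\longrightarrow\sigma\sum_i\nu_i\otimes\nu_i\int_0^\infty a(t\nu_i)\,dt\qquad(r\to\infty).\tag{1.1}$$
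Since $\operatorname{div}T(u)=0$, the directions are *balanced*: $\sum\nu_i=0$.

**Known results.**

* Wang and Wei [15] proved that every finite-index solution belongs to some $\mathcal M_{2n}$, for a class of potentials containing the classical one. The converse is in [7].
* The best general lower bound I know is Mantoulidis' $\operatorname{ind}u\ge n-1$, which he expected to be sharp [10].
* For the sine-Gordon potential, Liu and Wei [9] showed that $\operatorname{ind}u=n(n-1)/2$ and that the ends come in opposite pairs. The second fact is the key input to the Chodosh–Mantoulidis theorem on $p$-widths of surfaces [2]. Liu and Wei asked what the index is for other potentials.
* For the classical potential, the saddle solution ($n=2$) has index one [13]. Solutions with many ends were built from the Toda system in [5] and from $n$ generic lines in [8]. The latter have $n(n-1)/2$ widely separated unstable crossings, so their index is at least that large.

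**Theorem 1.** *For every $W$ as above and every $u\in\mathcal M_{2n}$ with $n\ge2$, we have $\operatorname{ind}u\ge2n-3$.*

**Theorem 2.** *Let $W=\frac14(1-u^2)^2$ and $n\ge3$. The $(2n-2)$-dimensional manifold of balanced $2n$-tuples of distinct directions has a nonempty open subset, each point of which is the tuple of directions of some $u\in\mathcal M_{2n}$ with $\operatorname{ind}u=2n-3$.*

**Corollary.** *For $\Delta u=u^3-u$ the following hold.*

1. *The least index on $\mathcal M_{2n}$ is exactly $2n-3$, for every $n\ge2$.*
2. *For every $n\ge4$, the index is not constant on $\mathcal M_{2n}$.*
3. *For every $n\ge3$, some $u\in\mathcal M_{2n}$ has no two opposite ends. The least index of a solution whose blow-down is not a union of lines is $3$.*

Part 1 also uses [13], and part 2 uses [8]. For part 3, tuples containing an opposite pair have codimension one when $n\ge3$, while four balanced directions always form two lines. I do not address the connectedness of $\mathcal M_{2n}$ or the existence of decaying Jacobi fields, which are also raised in [9].

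Theorem 1 comes from a Riemann–Hilbert problem whose coefficients are built from Modica's estimate. Counting test functions by holomorphic data is familiar for minimal surfaces [12].

The solutions in Theorem 2 are ladders. Two Toda interfaces as in [5] form the rails, and $n-2$ almost parallel rungs cross them. The two crossings on a rung interact through the internal mode of the kink, which the sine-Gordon kink lacks. This interaction bends the rungs so that they diverge in both directions and never cross each other.

## 2. Proof of Theorem 1

Let $\xi=W(u)-\frac12|\nabla u|^2$. Modica [11] proved $\xi\ge0$, and by [1] a zero of $\xi$ forces $u$ to be one-dimensional. So $\xi>0$. Also $\xi\to0$ at infinity. The equation gives
$$u_x\nabla u_y-u_y\nabla u_x=(-\xi_y,\xi_x).\tag{2.1}$$

**Step 1: near infinity, $\nabla u$ is nonzero and has degree $1-n$.** By balancing, the angle $\alpha_i$ between consecutive ends is less than $\pi$. Consider such a sector, with bisector $b$, in which (say) $u\to1$. Choose $m_-<\sqrt{W''(1)}<m_+$ with $m_+\sin(\alpha_i/2)<m_-$.

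Let $\Sigma$ be the parallel subsector at a large distance $M$ from the two ends, so that $m_-^2\le W''(u)\le m_+^2$ on $\Sigma$. Outside a compact set, $\partial_bu\ge 2c>0$ on the two closed strips of width $M$ between $\Sigma$ and the ends. Let $d_1,d_2,r$ be the distances to the two lines bounding $\Sigma$ and to its vertex. The maximum principle for $-\Delta+W''(u)$ gives
$$\partial_bu\ge c(e^{-m_+d_1}+e^{-m_+d_2})-Ce^{-m_-r}\quad\text{in }\Sigma .$$
Since $\min(d_1,d_2)\le r\sin(\alpha_i/2)$, we get $\partial_bu>0$ far out in the whole sector. So, across the sector, the argument $\theta$ of $\nabla u$ changes by $-(\pi-\alpha_i)+o(1)$. Summing over the sectors gives degree $1-n$.

**Step 2: a curve on which $\theta$ is monotone.** Fix a disc containing all critical points of $u$. For a small regular value $t$ of $\xi$, take the component of $\{\xi>t\}$ containing this disc, and let $\Omega_t$ be the Jordan domain enclosed by its outer boundary. These domains exhaust the plane as $t\downarrow0$.

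Fix one of them, $\Omega=\Omega_{t_0}$, with positively oriented unit tangent $\tau$. By (2.1), $|\nabla u|^2\partial_\tau\theta$ is the outer normal derivative of $\xi$, which is negative. Therefore
$$\theta:\mathbb R^2\setminus\Omega\to\mathbb R/2\pi(n-1)\mathbb Z$$
restricts to a diffeomorphism on $\partial\Omega$. Moreover $d\xi\wedge d\theta=|\nabla u|^2|\nabla\theta|^2dx\wedge dy\ge0$. By Stokes' theorem on $\Omega_t\setminus\Omega$, this form is integrable outside $\Omega$.

**Step 3: vector fields.** Define a smooth function $\mu>0$ by $\mu(\mu+|\nabla u|^2)=\xi^2$. Let $G=(\nabla u\otimes\nabla u+\mu I)^{1/2}$, so that $\det G=\xi$. We seek $X:\overline\Omega\to\mathbb R^2$, vanishing at a fixed point, with
$$G\,DX=\begin{pmatrix}a&b\\ b&-a\end{pmatrix}\ \text{in }\Omega,\qquad \nabla u\cdot\partial_\tau X=0\ \text{on }\partial\Omega .\tag{2.2}$$
Put $F=a-ib$. The integrability condition $X_{xy}=X_{yx}$ takes the form $\bar\partial F=\beta_1F+\beta_2\bar F$ with smooth coefficients. Since $\nabla u$ is an eigenvector of $G$, the boundary condition is $\operatorname{Re}(\bar\gamma F)=0$ with $\bar\gamma=(u_x+iu_y)\tau$. The winding number of $\gamma$ is $n-2\ge0$.

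By Vekua's theorem [14, Ch. IV], such a problem on a smooth Jordan domain, with winding number $j\ge0$, has a real solution space of dimension $2j+1$, and its solutions are smooth up to the boundary. So the solutions of (2.2) form a space of dimension $2n-3$. Each satisfies $|G\,DX|^2=-2\det(G\,DX)$, that is,
$$|\nabla u\cdot dX|^2+2\xi\det DX=-\mu|DX|^2.\tag{2.3}$$

On $\partial\Omega$, $X$ is a function of $\theta$. Extend it to the exterior by the same function. The extension is bounded and locally Lipschitz. Outside $\Omega$ it satisfies $\det DX=0$ and, by the boundary condition, $\nabla u\cdot dX=0$.

**Step 4: the second variation.** For a compactly supported Lipschitz field $Y$, put $\omega_Y=Y^1dY^2-Y^2dY^1$. Integrating by parts with $\Delta\nabla u=W''(u)\nabla u$, and using (2.1), gives
$$Q_u(Y\cdot\nabla u)=\int|\nabla u\cdot dY|^2-\int d\xi\wedge\omega_Y .$$
Take $Y=\eta X$, where $\eta\to1$ is a logarithmic cutoff equal to $1$ on $\Omega$, with $\int|\nabla\eta|^2\to0$. Then $\omega_Y=\eta^2\omega_X$.

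Outside $\Omega$, the form $\omega_X$ is a bounded multiple of $d\theta$, so $d\xi\wedge\omega_X$ is integrable. Also
$$\int_{\Omega_t}d\xi\wedge\omega_X=-2\int_\Omega(\xi-t)\det DX\qquad(t<t_0).$$
Letting $t\to0$ and using (2.3),
$$Q_u(\eta X\cdot\nabla u)\longrightarrow-\int_\Omega\mu|DX|^2 .$$
The limit is negative definite on a space of dimension $2n-3$. ∎

## 3. The saddle solution

After a dilation, from now on $W=\frac12(1-u^2)^2$, $H=\tanh$ and $\sigma=\frac43$. The operator $L_0=-\partial^2+W''(H)$ has spectrum $\{0,3\}\cup[4,\infty)$. Its eigenfunctions are $H'$ and the internal mode $\psi_1=\operatorname{sech}\cdot\tanh$.

We use a standard consequence. If $R$ is large and $\psi=\alpha H'+\psi^\perp$ is the orthogonal splitting in $L^2(-R,R)$, then
$$\int_{-R}^R\psi'^2+W''(H)\psi^2\ge c\|\psi^\perp\|_{H^1}^2-Ce^{-R}\|\psi\|^2_{H^1}.\tag{3.1}$$

The saddle solution was found in [3], and its spectrum was studied in [13, 6]. We need more precise facts, which we prove directly. Put $D=\cosh x\cosh y+\frac12$ and $\underline S=\sinh x\sinh y/D$.

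**Lemma 3.** *There is a solution $S$ that is odd in each variable and symmetric under $x\leftrightarrow y$, with $S_x>0$ for $y>0$ and $\underline S\le S\le H(x)H(y)$ for $x,y>0$. The function $K=S-H(x)H(y)$ satisfies*
$$|\nabla^iK|\le C_ie^{-\sqrt3\max(|x|,|y|)},\qquad e^{\sqrt3y}K(\cdot,y)\to-A\psi_1\ \text{ in }H^1(\mathbb R)\text{ as }y\to\infty,$$
*with $A>0$.*

*Proof.* With $N=\sinh x\sinh y$ and $E=\cosh x\cosh y$, a computation gives
$$\mathcal N\Big(\frac N{E+c}\Big)=\frac{2N\,[1-c(E+2c)]}{(E+c)^3}.$$
So in the first quadrant $c=0$ gives a supersolution and $c=\frac12$ a subsolution. Iterate $S\mapsto(4-\Delta)^{-1}(6S-2S^3)$, starting from $H(x)H(y)$. This monotone iteration preserves the symmetries, the bounds, and the inequality $S_x\ge0$ for $y>0$. Its limit is $S$, and strict positivity follows from the maximum principle.

The bounds give $|K|\le\frac12\operatorname{sech}x\operatorname{sech}y$. Hence
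$$|-K_{yy}+L_0K|\le C\operatorname{sech}x\operatorname{sech}^2y .$$
Write $K=a(y)\psi_1(x)+K^\perp$. Then $|a''-3a|\le Ce^{-2y}$, so $|a+Ae^{-\sqrt3y}|\le Ce^{-2y}$ for some $A$. Since $K^\perp$ is odd in $x$, the function $b(y)=\|K^\perp(\cdot,y)\|_2$ satisfies $b''\ge4b-Ce^{-2y}$ weakly. So $b\le C(1+y)e^{-2y}$. Symmetry and elliptic estimates give both assertions on $K$.

It remains to show $A>0$. Let $g(y)=\int_0^\infty(H(x)-S)\psi_1\,dx$, a bounded positive function. Convexity of $W'$ on $[0,1]$ gives $g''\le3g$. Hence $g\ge g(0)e^{-\sqrt3y}$, and so $A>0$. ∎

Let $\square_R=(-R,R)^2$, and let $B$ be the disc of radius $5/3$ about the origin.

**Lemma 4.** *For large $R$, every $w\in H^1(\square_R)$ with $\int_{\partial B}w=0$ satisfies*
$$\operatorname{dist}_{H^1}\big(w,\operatorname{span}\{S_x,S_y\}\big)^2\le CR^3q(w),$$
*where $q(w)=\int_{\square_R}\big(|\nabla w|^2+W''(S)w^2\big)+Ce^{-R/2}\|w\|_{H^1}^2$.*

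*Proof.* Let $\mathcal L=-\Delta+W''(S)$. For a positive function $Z$ on a domain $\Omega$,
$$\int_\Omega|\nabla w|^2+W''(S)w^2=\int_\Omega\Big(Z^2\Big|\nabla\frac wZ\Big|^2+\frac{\mathcal LZ}Zw^2\Big)+\int_{\partial\Omega}\frac{\partial_nZ}Zw^2 .\tag{3.2}$$
We treat the symmetry classes of the square separately, since they are mutually orthogonal.

*(a) $w$ is odd in $y$ (or, symmetrically, in $x$).* On $\{y>0\}$ use $Z=S_x+e^{-R/2}H(y)$. Since $|S|\ge\frac23|H(x)H(y)|$, we have $\mathcal LH(y)=(6S^2-2H(y)^2)H(y)\ge0$ for $|x|\ge2$. For a large fixed $M_0$, Hopf's lemma and Lemma 3 give $S_x\asymp H(y)$ on $|x|\le M_0$.

Thus $\mathcal LZ\ge-Ce^{-R/2}Z$, and $|\partial_nZ|\le Ce^{-R/2}Z$ on $\partial\square_R$. By (3.2) and the Poincaré inequality with weight $H(y)^2$, some $w_1=w-cS_x$ satisfies $\|w_1\|^2_{L^2(|x|\le M_0)}\le CR^2q(w)$. On slices with $|x|\ge M_0$, the function $w_1$ is orthogonal to $H'(y)$. So (3.1) gives $\|w_1\|_{H^1}^2\le CR^2q(w)$.

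*(b) $w$ is even in $x$ and $y$, and odd across the diagonals.* Apply (a) to the odd extension of $w1_{\{y>|x|\}}$. This function vanishes on a fixed open set, so $c^2\le CR^2q(w)$. Hence $\|w\|^2_{H^1}\le CR^3q(w)$.

*(c) $w$ is fully symmetric.* Let $M=\cosh^2x+\cosh^2y$ and $Z_0=(M-\frac{25}8)/D^2$. Outside $B$ we have $M\ge1+\cosh(\sqrt2r)\ge6.3$, and a computation gives
$$\mathcal LZ_0\ge(-\Delta+W''(\underline S))Z_0=\frac{D^2-9D+9(M-\frac{25}8)}{2D^4}>0 .$$
We also have $\partial_rM\le2(M-1)$ and $\partial_r\log D\ge\sinh r/(\cosh r+\frac12)$. So on $\partial B$,
$$\partial_r\log Z_0\le3.34-1.57<1.8 .$$
Further, $|\partial_nZ_0|\le Ce^{-R}$ on $\partial\square_R$. Let $\mathcal C=\{\min(|x|,|y|)<2\}$. Then $Z_0\asymp1$ on $\mathcal C\setminus B$, and $W''(S)\ge1$ outside $\mathcal C$.

In $B$ we use only $W''\ge-2$. The radial part of $w$ vanishes on $\partial B$, and the first Dirichlet eigenvalue of $B$ is $\frac9{25}j_{0,1}^2>2.08$. The other angular frequencies are at least $4$. For these, $g=r^4(10-r^2)$ satisfies
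$$-g''-\frac{g'}r+\frac{16g}{r^2}-2g=2r^6\ge0,\qquad \frac{g'}g\Big(\frac53\Big)>1.9 .$$
Hence, on our class, $\int_B(|\nabla w|^2-2w^2)-1.8\int_{\partial B}w^2$ is positive definite. By compactness it is at least $c\|w\|_{H^1(B)}^2$.

Now apply (3.2) on $\square_R\setminus B$ with $Z=Z_0+e^{-R/2}$. It gives
$$c\|w\|_{H^1(B)}^2+\int_{\square_R\setminus B} Z^2|\nabla(w/Z)|^2\le q(w).$$
By Poincaré's inequality, $\|w\|_{L^2(\mathcal C)}^2\le CR^2q(w)$. Finally, $\|w\|_{H^1}^2\le q(w)+3\|w\|^2_{L^2(\mathcal C)}$. ∎

## 4. Approximate ladders

Fix $k=n-2\ge1$. For small $\varepsilon>0$ define
$$e^{-4L}=\frac{\varepsilon^2}{12},\quad \Lambda=L^2,\quad m(x)=\operatorname{sech}2\varepsilon x,\quad f=L-\tfrac12\log m,\quad \kappa=\frac{4A^2}{\sqrt3}e^{-2\sqrt3L}\asymp\varepsilon^{\sqrt3}.$$
Then $f'=\varepsilon\tanh2\varepsilon x$ and $\sigma f''=32e^{-4f}$.

**Conventions.** From now on, $O(\cdot)$ allows a factor $CL^C$, where the constants $C,c>0$ depend only on $n$. A function is *negligible* if it and its derivatives are $O(\varepsilon^i(1+|\mathbf x|)^{-i})$ for every $i$. We omit negligible terms. We fix a smooth even cutoff $\zeta$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

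The function $V(r)=-\operatorname{sech}^{\sqrt3}2r$ has $V''>0$ on an interval about $0$. In this interval choose $r_1<\dots<r_k$, symmetric about $0$. Define $s_j^0=r_j/\varepsilon$, and define small angles $\vartheta_1<\dots<\vartheta_k$ by
$$2\sigma\sin\vartheta_j=\varepsilon\kappa V'(r_j).$$
Our $2n$ directions are $(\pm1,\pm\varepsilon)/\sqrt{1+\varepsilon^2}$ and $(\sin\vartheta_j,\pm\cos\vartheta_j)$. They are distinct and balanced.

Let $\beta\ge0$ be smooth, with $\beta(t)=0$ for $t\le0$ and $\beta(t)=t$ for $t\ge1$. The rungs are the curves $x=\gamma_j(y)$, where
$$\gamma_j(y)=s_j^0+(s_j-s_j^0)\zeta(\varepsilon^{10}y)+\beta(|y|-\Lambda)\tan\vartheta_j .$$
Write $\gamma_j^0$ when $s=s^0$. Fix a small $c_0>0$ such that $V''>0$ on each $[r_j-c_0,r_j+c_0]$ and
$$\gamma^0_{j+1}-\gamma_j^0\ge5\rho,\qquad \rho(y):=c_0(\varepsilon^{-1}+\varepsilon\kappa|y|).$$
The parameter $s$ ranges over the cube $\mathcal S=\{|s_j-s_j^0|\le c_0/(2\varepsilon)\}$.

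Put $l_j=f(s_j)$, $H_j=H((x-\gamma_j(y))\cos\vartheta_j)$, and
$$U=H\Big(\frac{y-f}{\sqrt{1+\varepsilon^2}}\Big)H\Big(\frac{y+f}{\sqrt{1+\varepsilon^2}}\Big),$$
$$v=v^s=U\prod_jH_j+\sum_j(-1)^{k-j}\big[K(x-s_j,y-l_j)-K(x-s_j,y+l_j)\big].$$
We replace $v^s$ by $v^{s^0}+\zeta(\varepsilon^{11}|\mathbf x|)(v^s-v^{s^0})$. This negligible change makes $v^s$ independent of $s$ outside a compact set. Outside the boxes $\mathcal B_j=(s_j,0)+\square_\Lambda$, the function $v$ equals locally either $\pm U$ or one of the $\pm H_j$, up to negligible terms.

**The rails.** Writing $U=ab$, we have
$$\mathcal N(ab)=b\mathcal N(a)+a\mathcal N(b)-2\nabla a\cdot\nabla b+2ab(1-a^2)(1-b^2).$$
Since $f''=2(\varepsilon^2-f'^2)=2\varepsilon^2m^2$, this gives the first estimate in
$$\mathcal N(U)=O\big(\varepsilon^2m\,e^{-(|y|-f)_+}\big),\qquad\int_0^\infty\mathcal N(U)U_y\,dy=O(\varepsilon^3m).\tag{4.1}$$
For the second, the identity $\operatorname{div}T(U)=\mathcal N(U)\nabla U$ shows that the integral equals
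$$-e(U)(x,0)-\frac d{dx}\int_0^\infty U_xU_y\,dy=-32e^{-4f}+\sigma f''+O(\varepsilon^3m).$$

**The rungs.** We have $\mathcal N(H_j)=\gamma_j''\cos\vartheta_j\,H'+(\sin^2\vartheta_j-\gamma_j'^2\cos^2\vartheta_j)H''$. Since $\int H'H''=0$,
$$\|\mathcal N(H_j)\|_2+\int|y|^{1/2}\Big|\int\mathcal N(H_j)\partial_xH_j\,dx\Big|\,dy=O(\varepsilon^2).\tag{4.2}$$

**The boxes.** For $L\le l\le L+C$, let $U_l(y)=H(y-l)H(y+l)$ and
$$v_l=H(x)U_l(y)+K(x,y-l)-K(x,y+l).$$
This function is odd in $x$ and even in $y$. We claim $\mathcal N(v_l)=O(\kappa)$.

For $y\ge0$, the difference $v_l-S(x,y-l)$ and its derivatives are $O(e^{-\sqrt3(y+l)})$. This proves the claim for $y\ge l$. For $|y|\le l$, put $p_\pm=H(x)\pm S(x,y\mp l)$. Then
$$v_l=-H(x)+p_++p_-+O(e^{-4l})\quad\text{in }C^2.$$
The functions $-H$ and $-H+p_\pm$ are solutions, and $p_+p_-=O(\kappa)$. The claim follows.

In $\mathcal B_j$, with $\bar x=x-s_j$ and $l=l_j$, Taylor expansion gives, in $C^2$,
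$$(-1)^{k-j}v=v_l(\bar x,y)+f'(s_j)\,\bar xH(\bar x)\,\partial_lU_l(y)+O(\varepsilon^2).\tag{4.3}$$
The first term is odd in $\bar x$ and the second is even. Therefore, in $\mathcal B_j$,
$$\mathcal N(v)=O(\varepsilon),\qquad\mathcal N(v)v_y=\Xi_j+O(\kappa),\quad\text{where }\Xi_j=O(\varepsilon)\text{ is odd in }\bar x .\tag{4.4}$$

**Lemma 5.** *Uniformly on $\mathcal S$,*
$$\int e(v^s)-e(v^{s^0})=\text{const}+\kappa\sum_j\big[V(\varepsilon s_j)-V'(r_j)\,\varepsilon s_j\big]+o(\kappa).$$

*Proof.* We have $\int e(H_j)\,dx=\sigma[1+(1+\gamma_j'^2)\cos^2\vartheta_j]/(2\cos\vartheta_j)$. So moving $s^0_j$ to $s_j$ changes the energy of $H_j$ by
$$-2\sigma(s_j-s_j^0)\sin\vartheta_j+O(\varepsilon^8).$$
The remaining dependence on $s$ is through $\int_{\mathcal B_j}e(v)-e(U)$. By (4.3) and parity, this equals $I(l_j)+O(\varepsilon^2)$, where $I(l)=\int_{\square_\Lambda}e(v_l)-e(U_l)$.

For $y\ge0$ we have $\partial_lv_l=-\partial_yv_l+O(\kappa^{1/2})$. Also $\mathcal N(U_l)=O(\varepsilon^2)$. Using the stress tensor again,
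$$I'(l)=-2\int_{\square_\Lambda\cap\{y>0\}}\mathcal N(v_l)\partial_yv_l+O(\varepsilon^2)=2\int_{-\Lambda}^\Lambda e(v_l)(x,0)\,dx-2\sigma+O(\varepsilon^2).$$
By Lemma 3, $v_l(\cdot,0)=-H+2Ae^{-\sqrt3l}(\psi_1+o(1))$ in $H^1(-\Lambda,\Lambda)$. Since $\langle L_0\psi_1,\psi_1\rangle=2$ and $\sqrt3<2$, we get $I'(l)=(8A^2+o(1))e^{-2\sqrt3l}$. Hence $I(f(s_j))=\text{const}+\kappa V(\varepsilon s_j)+o(\kappa)$. ∎

## 5. The variational setting

We let the interfaces move by diffeomorphisms. Fix $\varpi\in C_c^\infty(-\frac34,\frac34)$ with $\sum_{p\in\mathbb Z}\varpi(\cdot-p)=1$. A *spline* is a function $\sum t_p\varpi(\cdot-p)$. It equals $t_p$ on the plateau $[p-\frac14,p+\frac14]$.

Let $\mathcal H$ be the Hilbert space of $z=(h_+,h_-,g_1,\dots,g_k,\phi)$, where $h_\pm$ and $g_j$ are splines, the $g_j$ have $t_p=0$ for $|p|<\Lambda+1$, and
$$\|z\|^2=\|\phi\|_{H^1(\mathbb R^2)}^2+\sum_\pm\big(\|h_\pm'\|_2^2+\varepsilon h_\pm(0)^2\big)+\sum_j\|g_j'\|_2^2<\infty .$$
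Compactly supported elements are dense.

Put $d=1+\frac12(f-L)\asymp1+\varepsilon|x|$. Choose a cutoff $\chi_+$ equal to $1$ for $d\le y\le3f$ and supported in $\frac d2\le y\le4f$, with $|\partial_y\chi_+|\le C/d$ and $|\partial_x\chi_+|\le C\varepsilon/d$. Let $\chi_-(x,y)=\chi_+(x,-y)$, and set
$$\mathsf h=\sum_\pm h_\pm(x)\chi_\pm,\qquad\mathsf g=\sum_jg_j(y)\,\zeta\Big(\frac{x-\gamma_j^0(y)}{\rho(y)}\Big),\qquad X=(\mathsf g,\mathsf h).$$
The supports of $\mathsf g$ and $\mathsf h$ are disjoint. Since $\rho\ge2c_0\sqrt{\kappa|y|}$,
$$|h_\pm|\le C(d/\varepsilon)^{1/2}\|z\|,\qquad|g_j|\le|y|^{1/2}\|z\|,\qquad\|DX\|_\infty\le C\kappa^{-1/2}\|z\|.\tag{5.1}$$

We record bounds on $v_y$. On the support of $\mathsf h$,
$$|v_y|+|\nabla v_y|\le Ce^{-\frac32||y|-f|}.\tag{5.2}$$
Let $Z_\pm=\pm4e^{-2f\pm2y}\prod_jH(x-s_j)$ and $Z=Z_++Z_-$. In the gap $|y|\le d$, expanding $U$ and using Lemma 3 gives, in $C^1$,
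$$Z_\pm=O(\varepsilon m^{1/2}),\qquad v_y-Z=O\Big(\varepsilon^2m^{1/4}+\kappa^{1/2}\sum_j1_{\mathcal B_j}\Big).\tag{5.3}$$
Also, $v_x$ is negligible wherever the cutoffs in $\mathsf g$ vary. Together with (5.1)–(5.3), this gives
$$\|v_y\nabla\mathsf h\|_2+\|v_x\nabla\mathsf g\|_2=O(\|z\|).\tag{5.4}$$

On $\mathcal O=\{\|DX\|_\infty<\frac12\}$ define $\Psi_z=\mathrm{id}+X$ and $u_z=(v^{s^0}+\phi)\circ\Psi_z^{-1}$. The point $z_s=(0,\dots,0,v^s-v^{s^0})$ corresponds to $v^s$. For compactly supported $z$, put $\mathcal E(z)=\int e(u_z)-e(v^{s^0})$. With $v=v^s$ and $\hat v=v+\phi$, a change of variables gives
$$\begin{aligned}\mathcal E(z_s+z)-\mathcal E(z_s)={}&\int\mathcal N(v)(\phi-X\cdot\nabla v)+\int\Big[\tfrac12|\nabla\phi|^2+W(\hat v)-W(v)-W'(v)\phi\Big]\\&+\int[T(\hat v)-T(v)]:DX+\int\Big[\frac{|\hat v_y\nabla\mathsf h|^2}{2(1+\mathsf h_y)}+\frac{|\hat v_x\nabla\mathsf g|^2}{2(1+\mathsf g_x)}\Big].\end{aligned}\tag{5.5}$$
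We have $\|e(v)^{1/2}DX\|_2\le C_\varepsilon\|z\|$, and the linear term is bounded in the next proof. So (5.5) extends $\mathcal E$ to a smooth function on $\mathcal O$.

**Lemma 6.** *We have $\|D\mathcal E(z_s)\|=O(\varepsilon)$. On the ball of radius $\varepsilon^{9/10}$ about $z_s$, we have $\|D^3\mathcal E\|=O(\kappa^{-1/2})$.*

*Proof.* Let $\|z\|=1$. By (4.1), (4.2) and (4.4), $\|\mathcal N(v)\|_2=O(\varepsilon)$ and $\int\mathcal N(v)v_x\mathsf g=O(\varepsilon^2)$.

At points of the half-plane $\pm y>0$ where $\mathsf h\ne h_\pm$, we have $U_y=O(\varepsilon)$. So (4.1) and (5.1) give $\int\mathcal N(U)U_y\mathsf h=O(\varepsilon^{3/2})$. In $\mathcal B_j$ we have $\mathsf h=O(\varepsilon^{-1/2})$ and $\mathsf h(x,y)-\mathsf h(s_j,y)=O(1)$. By (4.4), the box changes this integral by $O(\varepsilon+\kappa\varepsilon^{-1/2})=O(\varepsilon)$.

Now consider third derivatives in (5.5). Those of the second integral are bounded, by Sobolev's inequality. Those of the third contain one factor $DX$ and at least two factors $\phi$, so (5.1) applies. In the last integral, $z\mapsto\hat v_y\nabla\mathsf h\in L^2$ is quadratic. By (5.1) and (5.4), its $i$-th derivative on the ball is $O(\kappa^{(1-i)/2})$. The $i$-th derivative of $z\mapsto(1+\mathsf h_y)^{-1}\in L^\infty$ is $O(\kappa^{-i/2})$. The same holds for $\mathsf g$, and Leibniz' rule finishes the proof. ∎

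The map $z\mapsto u_z$ is not injective, so we add a penalty. Fix a nonzero $\omega\ge0$ in $C_c^\infty(-\frac14,\frac14)$. The *pins* $\omega_p$ are the following functions, with the labels $\pm$ and $j$ suppressed:

* rail pins $\omega(x-p)\,\omega(y\mp f(x))\,v^s_y$, for $p\in\mathbb Z$;
* rung pins $\omega(y-p)\,\omega(x-\gamma_j(y))\,v^s_x$, for $|p|\ge\Lambda+1$;
* $k$ central pins, given by the last formula with $p=0$.

Their supports are disjoint, and $X$ is constant on each support. We have $\int\omega_pv_y\ge c$ for rail pins, and $\int\omega_pv_x\ge c$ for the others. Define
$$P_p(s,z)=\int\omega_p\,(v^{s^0}+\phi-v^s),$$
$$\lambda_1=\varepsilon^{3/2}\int(h_+-h_-)\,m^2\tanh(2\varepsilon x)\,dx,\qquad\lambda_2=\varepsilon^{3/2}\int(h_++h_-)\,m^2dx,$$
$$\mathcal F(s,z)=\mathcal E(z)+\tfrac12\sum_pP_p(s,z)^2+\tfrac12|\lambda(z)|^2 .$$

## 6. The Hessian

**Proposition 7.** *For small $\varepsilon$ and all $s\in\mathcal S$, the form $\mathbf B=D_z^2\mathcal F(s,z_s)$ has index $2k+1$ and an inverse of norm $O(1)$.*

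*Proof.* By the min-max principle, it suffices to find a subspace of codimension $2k+1$ on which $\mathbf B\ge L^{-C}\|z\|^2$, and a subspace of dimension $2k+1$ on which $\mathbf B\le-L^{-C}\|z\|^2$. Let $\|z\|=1$. We write $\simeq$ for equality up to $O(\varepsilon^c)$, measured in $L^2$ for functions.

Let $R=L/2$. Choose $\tilde f=f+O(\varepsilon)$ in $C^2$, with $\tilde f=l_j$ for $|x-s_j|\le\Lambda$. Define the tubes
$$\mathcal T_\pm=\{|y\mp\tilde f(x)|<R\},\qquad\mathcal T_j=\{|x-\gamma_j(y)|<R\}.$$
Outside the tubes, $W''(v)=4+O(\varepsilon^c)$.

**Step 1: extracting the interaction of the rails.** Differentiating (5.5) twice and integrating by parts,
$$\begin{aligned}D^2\mathcal E(z_s)[z,z]=\int&|\nabla\phi-v_y\nabla\mathsf h-v_x\nabla\mathsf g|^2+W''(v)\phi^2\\&+2\phi\big(\nabla\mathsf h\cdot\nabla v_y+\nabla\mathsf g\cdot\nabla v_x+\mathcal N(v)\operatorname{div}X\big).\end{aligned}$$
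The term with $\mathcal N(v)$ is $O(\varepsilon\kappa^{-1/2})\simeq0$.

Let $\hat{\mathsf h}$ equal $\mathsf h$ in the gap and $h_\pm$ for $\pm y\ge d$. Put
$$\mathbf a=\Big(\sum_\pm h_\pm'v_y1_{\mathcal T_\pm},\ \sum_jg_j'v_x1_{\mathcal T_j}\Big),\qquad a_0=\sum_\pm h'_\pm v_{xy}1_{\mathcal T_\pm}.$$
By (5.1)–(5.3), and since $v_{xy}=O(\varepsilon^2)$ on the support of $\mathsf g$,
$$v_y\nabla\mathsf h+v_x\nabla\mathsf g\simeq\mathbf a+(0,\hat{\mathsf h}_yZ),\qquad\nabla\mathsf h\cdot\nabla v_y+\nabla\mathsf g\cdot\nabla v_x\simeq a_0+\hat{\mathsf h}_yZ_y .$$

Now set
$$\phi_*=\sum_\pm(\hat{\mathsf h}-h_\pm)Z_\pm,\qquad G=\sum_\pm(\hat{\mathsf h}-h_\pm)\partial_yZ_\pm,\qquad\psi=\phi-\phi_* .$$
Then $\partial_y\phi_*=G+\hat{\mathsf h}_yZ$ and $G_y=4\phi_*+\hat{\mathsf h}_yZ_y$. Each term in these two identities is $O(\varepsilon^{1/2}m^{1/4}e^{-(|y|-d)_+})$. Hence each has $L^2$ norm $O(1)$, and its restriction to the tubes is $\simeq0$. Also $\partial_x\phi_*\simeq0$.

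Substitute $\phi=\psi+\phi_*$. The terms that involve $\phi_*$, $G$ or $\hat{\mathsf h}_y$ are, up to $\simeq$,
$$2G\psi_y+G^2+8\psi\phi_*+4\phi_*^2+2(\psi+\phi_*)(G_y-4\phi_*)=\partial_y(2G\psi+G\phi_*)+\hat{\mathsf h}_y(\phi_*Z_y-GZ).$$
Here $\phi_*Z_y-GZ=-64e^{-4f}(h_+-h_-)\prod_jH(x-s_j)^2$ and $\int\hat{\mathsf h}_y\,dy=h_+-h_-$. Therefore
$$\mathbf B(z)\simeq B_0+\sum_p\Big(\int\omega_p\psi\Big)^2-\frac{16}3\varepsilon^2\int m^2(h_+-h_-)^2dx+|\lambda|^2,\tag{6.1}$$
where $B_0=\int|\nabla\psi-\mathbf a|^2+W''(v)\psi^2+2a_0\psi$.

**Step 2: localization.** The tubes meet in the $2k$ squares $(s_j,\pm l_j)+\square_R$. Removing the squares cuts the tubes into *arms*.

After a shear of slope $O(\varepsilon)$, an arm is a straight strip on which $v$ is $O(\varepsilon^c)$-close in $C^2$ to $\pm H$ of the transverse variable. Let $Y=\pm H'$ be the transverse derivative of this model. Split $\psi=\alpha Y+\psi^\perp$ orthogonally on each slice. Put $b=h_\pm-\alpha$ on rail arms and $b=g_j-\alpha$ on rung arms. By (3.1), the arm contributes to $B_0$ at least
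$$\sigma\int b'^2+c\|\psi^\perp\|_{H^1}^2-O(\varepsilon^c).$$

On a square, $v$ is $O(\varepsilon^c)$-close in $C^2$ to $\pm S$, in centred coordinates. Let $Y=\pm S_y$, $\bar h=h_\pm-h_\pm(s_j)$ and $w=\psi-\bar hY$. Since $\mathcal LY=0$, the model integrand of $B_0$ equals
$$|\nabla w|^2+W''(S)w^2-\operatorname{div}\big((\bar h^2Y-2\bar h\psi)\nabla Y\big).$$
The divergence term is $\simeq0$ after integration, because $\partial_nY=O(\varepsilon^c)$ on the boundary of the square.

Impose the $2k$ conditions $\int_{\partial B}w=0$. Lemma 4 then gives
$$B_0\ge\sigma\sum_{\rm arms}\int b'^2+L^{-C}N_0^2-O(\varepsilon^c),\tag{6.2}$$
where
$$N_0^2=\|\psi\|^2_{H^1(\text{outside the tubes})}+\sum_{\rm arms}\|\psi^\perp\|_{H^1}^2+\sum_{\rm squares}\operatorname{dist}_{H^1}(w,\operatorname{span}\{S_x,S_y\})^2 .$$

**Step 3: using the pins.** Let $N^2=N_0^2+\sum_{\rm arms}\int b'^2+\sum_p(\int\omega_p\psi)^2+\varepsilon^c$. We claim
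$$\|\psi\|_{H^1}+\sum\|h'_\pm\|_2+\sum\|g_j'\|_2=O(N).\tag{6.3}$$

Start with a rung. On its middle arm, $g_j=0$, so $\alpha'=-b'$. The central pin then gives $\|\psi\|_{H^1}=O(N)$ on that arm. In each adjacent square, write $w=c_1S_x+c_2Y+O(N)$, where $c_1,c_2=O(1)$. On the horizontal sides, $Y=O(\varepsilon^c)$ and $S_x=\pm H'+O(\varepsilon^c)$. Comparing traces on the inner side gives $c_1=O(N)$. Comparing traces on the outer side then gives $\alpha=O(N)$ on the outer arm, up to $|y|=\Lambda$.

On the plateau of a rung pin we again have $\alpha'=-b'$. So the pins give $\sum_p\alpha(p)^2=O(N^2)$. Since $g_j=b+\alpha$, the differences of consecutive coefficients of $g_j$ have $\ell^2$ norm $O(N)$. Thus $\|g_j'\|_2+\|\alpha\|_{H^1}=O(N)$.

On a rail, extend the splitting $\psi=\alpha Y+\psi^\perp$ to the squares by setting $\alpha=\bar h+c_2$. Because $c_1=O(N)$, we have $\|\psi^\perp\|_{H^1}=O(N)$ there too. The function $b=h_\pm-\alpha$ is constant on each square. Comparing traces on the vertical sides shows that its jumps are $O(N)$. The argument with pins now applies to the rail, and (6.3) follows.

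**Step 4: positivity.** Impose one more condition, $\int(h_+-h_-)m^2=0$. With $t=\tanh2\varepsilon x$,
$$\int(h'^2-8\varepsilon^2m^2h^2)\,dx=2\varepsilon\int_{-1}^1\big((1-t^2)h_t^2-2h^2\big)\,dt .$$
The Legendre eigenvalues are $0,2,6,\dots$. For $h=h_+-h_-$, our condition removes the first mode and $\lambda_1$ controls the second. The mean of $h_++h_-$ is controlled by $\lambda_2$. So for any pair of functions satisfying the condition,
$$\sigma\sum_\pm\|h'_\pm\|_2^2-\frac{16}3\varepsilon^2\int m^2(h_+-h_-)^2+|\lambda|^2\ge c\sum_\pm\big(\|h'_\pm\|_2^2+\varepsilon h_\pm(0)^2\big).$$

Define $\tilde h_\pm$ by $\tilde h_\pm(0)=h_\pm(0)$, with $\tilde h'_\pm=b'$ on the arms and $\tilde h'_\pm=0$ on the squares. Then $\|\tilde h_\pm-h_\pm\|_\infty=O(1)$. After adding constants of size $O(1)$, the pair $\tilde h_\pm$ satisfies the condition. Replacing $h_\pm$ by $\tilde h_\pm$ changes the last two terms of (6.1) by $O(\varepsilon^{1/2})$. Applying the inequality to $\tilde h_\pm$ and using (6.2), we obtain
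$$\mathbf B(z)\ge L^{-C}N^2+c\,\varepsilon\sum_\pm h_\pm(0)^2-O(\varepsilon^c).$$
By (6.3) and the bounds on $\phi_*$, which depends only on $h_\pm$, we have $1=\|z\|^2=O\big(N^2+\varepsilon\sum h_\pm(0)^2\big)$. Hence $\mathbf B\ge L^{-C}\|z\|^2$ on a subspace of codimension $2k+1$.

**Step 5: negative directions.** We use (6.1) in the variables $(h,g,\psi)$. The choice $h_\pm\equiv\pm\varepsilon^{-1/2}$, $g=0$, $\psi=0$ gives $\mathbf B\simeq-\frac{64}3$.

By Theorem 1 there is $\Phi\in C_c^\infty$ with $Q_S(\Phi)<0$. Place $\Phi$ at the centre of one of the $2k$ squares. Choose finitely many bounded coefficients of $h_\pm$ so that $\psi=\Phi+\mathsf hv_y$ is orthogonal to all pins, and take $g=0$. Then $w\simeq\Phi+\text{const}\cdot Y$ in $H^1$ of that square, and so $\mathbf B\simeq Q_S(\Phi)$.

These $2k+1$ vectors have norm $O(1)$, and their mixed terms in (6.1) are $\simeq0$. They span the required subspace. ∎

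## 7. Proof of Theorem 2

**Step 1: a critical point of $\mathcal F$.** Note that $\varepsilon^{9/10}\kappa^{-1/2}=O(\varepsilon^c)$. By Lemma 6, Proposition 7 and the contraction principle, $\mathcal F(s,\cdot)$ has a unique critical point $z(s)$ within distance $\varepsilon^{9/10}$ of $z_s$. It is nondegenerate of index $2k+1$, depends smoothly on $s$, and satisfies
$$\|z(s)-z_s\|=O(\varepsilon),\qquad\mathcal F(s,z(s))=\mathcal E(z_s)+O(\varepsilon^2).$$
Since $O(\varepsilon^2)=o(\kappa)$, Lemma 5 and the strict convexity of $V$ show that $s\mapsto\mathcal F(s,z(s))$ has an interior minimum $s^*\in\mathcal S$. Put $z^*=z(s^*)$. Then $(s^*,z^*)$ is a critical point of $\mathcal F$, and the full Hessian there has index $2k+1$.

Write $u=u_{z^*}$, $\Psi=\Psi_{z^*}$, $v=v^{s^*}$ and $\hat v=u\circ\Psi$. Varying $\phi$ shows that $\mathcal N(u)$ is a locally finite combination of translated pins. In particular $u$ is smooth.

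Both $(\nabla u)\circ\Psi-\nabla v$ and $e(v)^{1/2}DX$ lie in $L^2$. Also $\hat v-v\in H^1$ and $|X|\le C_\varepsilon(1+|\mathbf x|)^{1/2}$. By Cauchy–Schwarz, $u$ inherits from $v$ both linear energy growth and the limit (1.1), with the directions of Section 4.

**Step 2: lifting variations.** Let $\varphi\in C_c^\infty$. Given finitely supported splines, with vector field $\dot X$, put
$$\dot\phi=\varphi\circ\Psi+\dot X\cdot(\nabla u)\circ\Psi .$$
The resulting $\dot z\in\mathcal H$ varies $u$ by exactly $\varphi$. If $s$ also varies, then
$$\dot P_p=\int\omega_p\big(\varphi\circ\Psi+\dot X\cdot\nabla\hat v-\dot s\cdot\partial_sv\big)+\dot s\cdot\int(\partial_s\omega_p)(\hat v-v).\tag{7.1}$$
The last term has $\ell^2$ norm $O(\varepsilon)|\dot s|$. In $\mathcal B_j$ we have $\partial_{s_i}v=-\delta_{ij}v_x+O(\varepsilon)$.

At the central pins $\dot X=0$, so there the equations $\dot P_p=0$ determine $\dot s$. Each remaining equation $\dot P_p=0$ determines one spline coefficient, and only finitely many of these are nonzero. This defines a linear map $J\varphi=(\dot s,\dot z)$ for which every $\dot P_p$ vanishes. Put $\ell(\varphi)=\lambda(\dot z)\in\mathbb R^2$. Criticality gives
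$$\int\mathcal N(u)\varphi+\lambda(z^*)\cdot\ell(\varphi)=0.\tag{7.2}$$

**Step 3: translations.** Let $\varphi_{i,r}=-\zeta(|\mathbf x|/r)\,\partial_iu$ for $i=1,2$. By dominated convergence, $\ell(\varphi_{i,r})\to\ell_i$ as $r\to\infty$, where $\ell_i$ is computed from (7.1) with $\varphi=-\partial_iu$.

For $i=1$, the central pins give $\dot s_j=1+O(\varepsilon)$. Hence $v_x+\dot s\cdot\partial_sv=O(\varepsilon)$ in the boxes. At rail pins outside the boxes, $v_x=\mp f'v_y+O(\varepsilon^3m)$. So $\|\dot h_\pm\pm f'\|_2=O(\varepsilon)$.

For $i=2$, we get $\dot s=O(\varepsilon^{1/2})$ and $\|\dot h_\pm-1\|_2=O(\varepsilon^{1/2})$. Therefore
$$\ell_1=(-\tfrac23\varepsilon^{3/2},0)+O(\varepsilon^2),\qquad\ell_2=(0,2\varepsilon^{1/2})+O(\varepsilon^{3/2}).$$
These vectors are linearly independent.

**Step 4: $u$ is a solution.** By (1.1) and balancing,
$$\int\mathcal N(u)\,\zeta(|\mathbf x|/r)\nabla u=-\int T(u)\nabla\big[\zeta(|\mathbf x|/r)\big]\longrightarrow\sigma\sum_i\nu_i=0 .$$
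So (7.2) and Step 3 give $\lambda(z^*)=0$. Then (7.2) gives $\mathcal N(u)=0$, and varying $\phi$ gives $P_p=0$ for all $p$. By the Keller–Osserman bound and the maximum principle, every nonconstant entire solution of $\Delta u=2u^3-2u$ satisfies $|u|<1$.

**Step 5: the index.** Since the penalty vanishes at the critical point,
$$D^2\mathcal F(s^*,z^*)[J\varphi,J\varphi]=Q_u(\varphi)+|\ell(\varphi)|^2 .$$
Suppose $Q_u$ is negative definite on a finite-dimensional space $E\subset C_c^\infty$. For large $r$, replace each $\varphi\in E$ by $\varphi+\sum_ic_i\varphi_{i,r}$, with the $c_i$ chosen to make $\ell$ vanish. By Step 3, the $c_i$ stay bounded as $r\to\infty$.

The functions $\partial_iu$ are Jacobi fields and the energy grows linearly. So this replacement changes $Q_u$ by at most $C_{\varepsilon,E}/r$ on the unit sphere of $E$. Hence $\dim E\le2k+1=2n-3$.

By [15], $u$ has finitely many ends. By (1.1), their directions are exactly our $2n$ directions. Theorem 1 now gives $\operatorname{ind}u=2n-3$.

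**Step 6: nearby directions.** Fix $\varepsilon$, and let $\nu'$ be a balanced tuple close to the tuple $\nu$ above. Choose a diffeomorphism $\Theta$ of the plane that tends smoothly to the identity as $\nu'\to\nu$. Outside a fixed disc, take $\Theta$ homogeneous of degree one and equal, on a fixed cone about each $\nu_i$, to the rotation taking $\nu_i$ to $\nu_i'$. Replace $u_z$ by $u_z\circ\Theta^{-1}$.

The energy density of $u_z$ then acquires the extra terms $\mathsf A\nabla u_z\cdot\nabla u_z+\mathsf aW(u_z)$. The coefficients $\mathsf A,\mathsf a$ vanish on the cones outside the disc, and their $i$-th derivatives are $o(1)(1+|\mathbf x|)^{-i}$. The density $e(v^{s^0})$ is integrable outside any such cones, and $|X|\le C_\varepsilon\|z\|(1+|\mathbf x|)^{1/2}$. So, after pulling back by $\Psi_z$, the extra terms define a smooth functional that tends to $0$ in $C^3$ on bounded subsets of $\mathcal O$.

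Step 1 therefore persists for $\nu'$ near $\nu$, and (1.1) holds with $\nu'$. In Steps 2 and 3, $\varphi$ is pulled back by $\Theta\circ\Psi$, and the estimates for $\ell_1,\ell_2$ acquire errors that tend to $0$ as $\nu'\to\nu$. Steps 4 and 5 use only that the directions are balanced. This proves Theorem 2. ∎
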